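# The converse theorem for Borcherds products and relations between special cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the converse theorem for Borcherds products for every even lattice of signature $(n,2)$ with $n\ge3$, and for $n=2$ unless the quadratic space is split. There is no hypothesis on the level or on hyperbolic planes, and the lattice is not changed. We also prove that rational and homological equivalence agree on special cycles of codimension $r<n/3$ on orthogonal modular varieties.

## 1. Introduction

Let $(V,Q)$ be a rational quadratic space of signature $(n,2)$, with $Q(x)=\frac12(x,x)$. Let $\mathbb D$ be a component of its hermitian domain. A positive vector $x\in V$ defines a rational quadratic divisor $\mathbb D_x$. For an even lattice $L\subset V$, let $L'$ be its dual, $\Gamma_L$ its discriminant kernel and $\rho_L$ its Weil representation, and write $L_p=L\otimes\mathbb Z_p$. Put

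$$I=\{(m,\mu)\in\mathbb Q_{>0}\times L'/L:\ m\equiv Q(\mu)\bmod 1\},\qquad Z(m,\mu)=\sum_{x\in\mu+L,\ Q(x)=m}\mathbb D_x .$$

Let $f=\sum c(m,\mu)q^m\mathfrak e_\mu\in M^!_{1-n/2}(\bar\rho_L)$ be weakly holomorphic with integral principal part. Borcherds [Bo98] constructed a meromorphic modular form $\Psi(f)$ with divisor $\frac12\sum c(-m,\mu)Z(m,\mu)$. All our modular forms on $\mathbb D$ may have a multiplier system of finite order. If $f$ has rational coefficients, we call $F$ *the Borcherds product of $f$* if $F^N$ is a constant multiple of $\Psi(Nf)$ for some $N\ge1$.

Borcherds asked whether every modular form with such a divisor arises in this way [Bo98, Problem 16.10]. The known cases are the following.

- Bruinier treated lattices that split $II_{1,1}\oplus II_{1,1}$ [Br02] or $II_{1,1}\oplus II_{1,1}(N)$ [Br14], for $n\ge3$. He also treated prime level and Witt index 2, after passing to a sublattice [Br14].
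- Stein developed the doubling method for the standard zeta function of $\rho_L$ [St21]. He used it to treat a class of lattices of squarefree level with anisotropic discriminant form [St23].
- Metzler [Me] treated lattices that split one copy of $II_{1,1}$, when $n>3$, or $n=3$ and the Witt index is 1.

These proofs go through the Kudla–Millson lift. For general $L$ that lift is not injective, because the $Z(m,\mu)$ are linearly dependent as divisors [Br14]. Let $S_L^+$ be the space of cusp forms of weight $1+n/2$ and type $\rho_L$ whose coefficients satisfy the same dependencies. Explicit equations are given in §3.

**Theorem A.** *Suppose that $n\ge3$, or that $n=2$ and $V$ has Witt index at most 1.*

1. *Let $L\subset V$ be any even lattice. Let $F\neq0$ be a meromorphic modular form for a finite index subgroup of $\Gamma_L$ whose divisor is a linear combination of the $Z(m,\mu)$. Then $F$ is the Borcherds product of some $f\in M^!_{1-n/2}(\bar\rho_L)$ with rational coefficients. If every $L_p$ splits a hyperbolic plane, the principal part of $f$ is integral.*
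2. *Every nonzero meromorphic modular form for a congruence subgroup whose divisor is supported on rational quadratic divisors is a Borcherds product for some $L\subset V$.*
3. *For every $L$, the cohomological Kudla–Millson lift has kernel $(S_L^+)^\perp$. The $Z(m,\mu)$ and the Hodge bundle span a subspace of $\operatorname{Pic}(\Gamma_L\backslash\mathbb D)_{\mathbb Q}$ of dimension $1+\dim S_L^+$.*

Part 1 fails in the split case $n=2$, and denominators in $f$ cannot be avoided in general (§4). For the failure when $n=1$, see [Br14, §1].

The second theorem concerns higher codimension. Let $SC^r(X_\Gamma)\subset CH^r(X_\Gamma)_{\mathbb Q}$ be the span of the special cycles on $X_\Gamma=\Gamma\backslash\mathbb D$, including products of special cycles of smaller codimension with powers of the Hodge class.

**Theorem B.** *Suppose that $3r<n$.*

1. *For every congruence subgroup $\Gamma$, the cycle class map $SC^r(X_\Gamma)\to H^{2r}(X_\Gamma,\mathbb Q)$ is injective. In fact, a nonzero element of $SC^r(X_\Gamma)$ has nonzero degree on some complete $r$-dimensional subvariety.*
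2. *Suppose that every $L_p$ splits $r$ hyperbolic planes. Then the Kudla–Millson lift of genus $r$ is injective. The cycles $Z(T,\mu)$ with $\mu\in(L'/L)^r$ span a subspace of the Chow group of dimension $1+\sum_{j=1}^r\dim S_L^{(j)}$. Here $S_L^{(j)}$ is the space of Siegel cusp forms of genus $j$, weight $1+n/2$ and type $\rho_L$.*

Bergeron, Li, Millson and Moeglin [BLMM] proved that special cycles span the rational classes of type $(r,r)$ for $r<(n+1)/3$. So for $3r<n$ the space $SC^r(X_\Gamma)$ maps isomorphically onto these classes. To my knowledge, for $r\ge2$ part 1 was known only for individual varieties whose Chow rings have been computed.

Injectivity of the lift was known in genus 1 and 2 under splitting hypotheses [Br14, Me, KZ]. Bruinier and Zuffetti [BZ] deduced dimension formulas in cohomology for $r\le2$. Both parts of Theorem B apply to the period spaces of quasi-polarized K3 surfaces of every degree, for $r\le6$.

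**Method.** Taking degrees on a special subvariety turns the generating series of special cycles into a theta series times an Eisenstein series. We must show that these products span enough cusp forms. In genus 1, their Petersson products with cusp forms are the period sums used by Metzler [Me]; compare [Wi]. The new observation is that the vanishing of these periods, together with the equations for $S_L^+$, is a Dirichlet problem on a weighted tree. The maximum principle solves it. In higher genus we use instead an Euler–Poincaré identity in the Weil representation, modelled on the support projections of Meyer and Solleveld [MS].

## 2. Special cycles and test forms

Fix $r\ge1$ and put
$$\kappa=1+n/2,\qquad \sigma=n+1-r.$$
For $x\in V^r$ write $Q(x)=\frac12((x_i,x_j))$. Put $T[a]=a^tTa$ and $q^T=e(\operatorname{tr}T\tau)$. We also regard $e(t)=e^{2\pi it}$ as a character of $\mathbb A_f/\hat{\mathbb Z}=\mathbb Q/\mathbb Z$.

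### 2.1. The Weil representation

Let $G$ and $G_{\mathbb Z}$ be the inverse images of $\mathrm{Sp}_{2r}(\mathbb Q)$ and $\mathrm{Sp}_{2r}(\mathbb Z)$ in $\mathrm{Mp}_{2r}(\mathbb R)$. Each $\gamma\in G$ carries a square root $j(\gamma,\tau)$ of $\det(C\tau+D)$. For symmetric $B$ and $\det a>0$, let $\mathbf n(B)$ and $\mathbf m(a)$ be the lifts with $j>0$ of $\left(\begin{smallmatrix}1&B\\0&1\end{smallmatrix}\right)$ and $\operatorname{diag}(a,a^{-t})$. Together with $G_{\mathbb Z}$ they generate $G$.

The group $G$ acts unitarily on the Schwartz space $\mathcal S=\mathcal S(V(\mathbb A_f)^r)$, with
$$\rho(\mathbf n(B))\varphi(x)=e(\operatorname{tr}BQ(x))\varphi(x),\qquad \rho(\mathbf m(a))\varphi(x)=(\det a)^{-\kappa}\varphi(xa).$$
This action extends to the space $\mathcal S'\supset\mathcal S$ of distributions. We write $\langle\Phi,\varphi\rangle=\Phi(\bar\varphi)$.

For $\mu\in(L'/L)^r$ let $\mathfrak e_\mu$ be the characteristic function of $\mu+\hat L^r$. These functions span a subspace $\mathcal S_L$ on which $G_{\mathbb Z}$ acts by $\rho_L$, and $\mathcal S$ is the union of the $\mathcal S_L$. For $\Phi\in\mathcal S'$ put $\Phi_L=\sum_\mu\Phi(\mathfrak e_\mu)\mathfrak e_\mu$. This is a constant multiple of the orthogonal projection to $\mathcal S_L$.

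For $\mathcal S'$-valued functions on the Siegel half space put
$$(g|\gamma)(\tau)=j(\gamma,\tau)^{-2\kappa}\rho(\gamma)^{-1}g(\gamma\tau).$$
If $g=\sum b_Tq^T$, then the $T$-th coefficient of $g|\mathbf m(a^{-1})\mathbf n(B)$ is
$$x\mapsto(\det a)^{-2\kappa}\,b_{T[a]}(xa)\,e\big(\operatorname{tr}B(T-Q(x))\big).\tag{1}$$

Let $M_L^{(r)}\supset S_L^{(r)}$ be the spaces of holomorphic modular forms and cusp forms for $G_{\mathbb Z}$ with values in $\mathcal S_L$. We write $(\cdot,\cdot)$ for the Petersson product. The coefficients of such a form satisfy $b_{T[a]}(xa)=b_T(x)$ for $a\in \mathrm{GL}_r(\mathbb Z)$. Also $b_T(x)=0$ unless $x\in(\hat L')^r$ and $T-Q(x)$ is half-integral.

An *invariant form* is an $\mathcal S'$-valued function $\Phi$ such that $\Phi|\gamma=\Phi$ for all $\gamma\in G$ and $\Phi_L\in M_L^{(r)}$ for all $L$.

### 2.2. Two lemmas on quadratic forms

For rational $T>0$ let $V_T$ be the variety $\{x\in V^r:Q(x)=T\}$.

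**Lemma 1.** *Let $r\le n-1$. Then $V_T(\mathbb Q)$ is dense in $V_T(\mathbb A_f)$. Every orbit of a congruence subgroup on $V_T(\mathbb Q)$ is the set of rational points of a compact open subset of $V_T(\mathbb A_f)$.*

*Proof.* This is standard. By Hasse–Minkowski there is $x\in V_T(\mathbb Q)$, and $x^\perp$ is indefinite of dimension at least 3. By Witt's theorem and the surjectivity of the spinor norm of $x^\perp$, the group $H=\operatorname{Spin}(V)$ acts transitively on rational points and on finite adelic points. The adelic orbit map is open. Strong approximation for $H$ gives density.

Let $K\subset H(\mathbb A_f)$ be compact open, and suppose $\gamma x=kx$ with $\gamma\in H(\mathbb Q)$ and $k\in K$. By strong approximation for $H_x=\operatorname{Spin}(x^\perp)$, there is $\delta\in H_x(\mathbb Q)$ with $\gamma\delta\in K$. Hence $Kx\cap V_T(\mathbb Q)=(H(\mathbb Q)\cap K)x$. An orbit of a congruence subgroup is a finite union of such sets. ∎

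**Lemma 2.** *Suppose $L_p$ splits $r$ hyperbolic planes. Let $x\in(L_p')^r$, and let $T-Q(x)$ be half-integral over $\mathbb Z_p$. Then there is $x'\equiv x\bmod L_p^r$ with $Q(x')=T$ such that, for $a\in M_r(\mathbb Q_p)$,*
$$x'a\in(L'_p)^r\iff a\in M_r(\mathbb Z_p).$$

*Proof.* Let $e_i,f_i$ be the hyperbolic pairs. We may assume that $x$ is orthogonal to them. Write $T-Q(x)=\frac12(C+C^t)$ with $C$ integral, and take $x_i'=x_i+e_i+\sum_jC_{ij}f_j$. ∎

### 2.3. Special cycles

Let $\Gamma$ be a neat arithmetic group. Let $\mathcal L$ be the bundle of weight one modular forms and $\xi=-c_1(\mathcal L)$. A positive definite subspace $U\subset V$ gives a modular variety $X_U$ for $U^\perp$ and a finite map $\iota_U:X_U\to X_\Gamma$. For $T\ge0$ and $\Gamma$-invariant $\varphi\in\mathcal S$ put
$$Z(T,\varphi)=\xi^{\,r-\operatorname{rk}T}\sum_x\varphi(x)\,\iota_{\langle x\rangle*}[X_{\langle x\rangle}].$$
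The sum is over $\Gamma$-orbits of $x\in V^r$ with $Q(x)=T$ and positive definite span $\langle x\rangle$. We write $Z(T,\mu)=Z(T,\mathfrak e_\mu)$.

These classes are compatible with change of level. We view them in $CH^r=\varinjlim_\Gamma CH^r(X_\Gamma)_{\mathbb C}$. The rational Chow group at any level, neat or not, injects into this limit. Let $SC^r$ be the span of all $Z(T,\varphi)$. By Lemma 1, for $r<n$ it contains $SC^r(X_\Gamma)$ for every congruence subgroup $\Gamma$.

Put
$$\Theta=\Theta_V=\sum_TZ(T,\cdot)\,q^T,\qquad \theta_U=\sum_{x\in U^r}\delta_x\,q^{Q(x)}.$$
The theta series $\theta_U$ is $G$-invariant in weight $\frac12\dim U$. We use three known results.

**(F1) Modularity** [Bo99, McG, Zh, BR]. For every $L$ we have $\Theta_L\in M_L^{(r)}\otimes CH^r$.

The class $Z(T,\varphi)$ depends only on the restriction of $\varphi$ to $\{Q=T\}$, and it equals $Z(T[a],\varphi(\cdot\,a^{-1}))$. Hence, by (1), $\lambda(\Theta)$ is an invariant form for every linear functional $\lambda$ on $CH^r$. For $g\in S_L^{(r)}$ put
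$$\mathrm{KM}(g)=(\Theta_L,g)\in SC^r.$$
Its cohomology class is the Kudla–Millson lift of $g$.

**(F2) Pullback** [YZZ, §3]. We have $\iota_U^*\Theta_V=\theta_U\otimes\Theta_{U^\perp}$.

**(F3) Siegel–Weil** [Ku, Theorem 4.1]. Let $W$ have signature $(n',2)$ and Witt index at most $n'-r$. Let $G^0_{\mathbb Z}\subset G_{\mathbb Z}$ be the Siegel parabolic subgroup, and form in weight $1+n'/2$ the series
$$E_W(\tau,s)=\sum_{\gamma\in G^0_{\mathbb Z}\backslash G_{\mathbb Z}}\big(\det(\operatorname{Im}\tau)^s\delta_0\big)|\gamma .$$
Its meromorphic continuation is holomorphic at $s=0$. On a modular variety $X$ for $W$,
$$\operatorname{vol}(\Theta_W)=\operatorname{vol}(X)\,E_W(\tau,0).$$
Here $\operatorname{vol}(\xi^j[Y])$ is the integral over $Y$ of the top power of the Chern form of $\mathcal L^{-1}$.

By [Mu], this volume is the intersection number $\bar Y\cdot\xi^{\dim Y}$ on the Baily–Borel compactification. Kudla states (F3) on the full Shimura variety. The cycles and $\mathcal L$ are defined over $\mathbb Q$, and the Galois group permutes the components transitively. So all components contribute equally, and (F3) holds on each of them.

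### 2.4. Test forms

Call a positive definite subspace $U$, possibly zero, *admissible* if
$$k:=n-\dim U-r\ \ge\ \text{Witt index of }U^\perp .$$
The Baily–Borel boundary of $X_U$ is then empty or of dimension less than $k$. So $k$ general sections of a very ample power of $\mathcal L$ cut out a complete $r$-dimensional variety $C_U\subset X_U$. Define
$$d_U(z)=\int_{C_U}\iota_U^*z\Big/\int_{C_U}\xi^r\qquad(z\in CH^r).$$

This depends only on the cohomology class of $z$. If $\iota_U^*z=[Y]$, it equals $(\bar Y\cdot\xi^k)/(\bar X_U\cdot\xi^{k+r})$. Hence it is independent of the sections and of the level. Also $d_U(\xi z')=d_U(z')$ for $z'\in CH^{r-1}$. By (F2) and (F3),
$$\mathcal E_U:=d_U(\Theta)=\theta_U\otimes E_{U^\perp}(\tau,0).\tag{2}$$

For $g=\sum b_Tq^T\in S_L^{(r)}$ and $x\in V_T(\mathbb A_f)$ put
$$u_g(x,s)=\sum_{a\in \mathrm{GL}_r(\mathbb Q)/\mathrm{GL}_r(\mathbb Z)}b_{T[a]}(xa)\,|\det a|^{-\sigma-2s}.$$
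If $xa\in(\hat L')^r$, then $2Ta=(x,xa)$ has bounded denominators, uniformly for $x$ in a compact set. So the series converges for large $\operatorname{Re}s$.

**Lemma 3.** *Let $U$ be admissible. If $\dim U<r$, then $(g,\mathcal E_{U,L})=0$. If $U$ has basis $x\in V_T(\mathbb Q)$, then $u_g(x,s)$ continues meromorphically and is holomorphic at $0$, and $(g,\mathcal E_{U,L})$ is a nonzero multiple of $u_g(x,0)$.*

*Proof.* Since $\theta_U$ is invariant,
$$(\theta_U\otimes E_{U^\perp}(s))_L=\sum_{\gamma\in G^0_{\mathbb Z}\backslash G_{\mathbb Z}}\Big(\det(\operatorname{Im}\tau)^s\sum_{y\in(U\cap L')^r}q^{Q(y)}\mathfrak e_y\Big)\Big|\gamma .$$
Replace $s$ by $\bar s$ and unfold the Petersson product with $g$, for large $\operatorname{Re}s$. Only $y$ of rank $r$ contribute, because $g$ is cuspidal. The result is a nonzero constant times
$$\Gamma_r(\tfrac\sigma2+s)\sum_{y\bmod \mathrm{GL}_r(\mathbb Z)}b_{Q(y)}(y)\det(4\pi Q(y))^{-\sigma/2-s},$$
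where $\Gamma_r$ is Siegel's gamma function. The sum is empty if $\dim U<r$. Otherwise put $y=xa$. The Petersson product is holomorphic wherever the Eisenstein series is, and $\Gamma_r(\sigma/2)$ is finite and nonzero. ∎

## 3. Divisors and the maximum principle

In §§3–4 we take $r=1$, so $\sigma=n$, and we assume the hypothesis of Theorem A. Then $U=0$ is admissible.

For $i=(m,\mu)\in I$ and an integer $t\ge1$, write $|i|=m$ and $ti=(t^2m,t\mu)$. For positive $x\in L'$ write $[x]=(Q(x),x+L)$. We write $b(i)$ for the coefficients of a cusp form. Let
$$J_p=\{(m,\mu)\in I:\ \text{some }x\in\mu+L_p\text{ has }Q(x)=m\text{ and }x\notin pL'_p\}.$$
These sets have four properties.

**(a)** If $i\notin J_p$, then $Z(i)=\sum_{pj=i}Z(j)$. Indeed, the vectors $x$ with $[x]=i$ are then exactly the $py$ with $y\in L'$ and $p[y]=i$.

**(b)** Let $p\nmid t$. Then $i\in J_p$ if and only if $ti\in J_p$. Also $j\mapsto tj$ is a bijection from $\{j:pj=i\}$ to $\{j:pj=ti\}$. Indeed, a solution of $pj=i$ is uniquely determined away from $p$, and $t$ is a $p$-adic unit.

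**(c)** If $L_p$ splits a hyperbolic plane, then $J_p=I$, by Lemma 2. This holds for all $p\nmid2|L'/L|$.

**(d)** If $i\in J_p$ for all $p$, then $i=[x]$ for a primitive $x\in L'$. This follows from Lemma 1, since primitivity is automatic at almost all primes.

Define $S_L^+\subset S_L^{(1)}$ by the equations, for all primes $p$,
$$b(i)=\sum_{pj=i}b(j)\qquad(i\notin J_p).\tag{$R_p$}$$

For a finite set $\Sigma$ of primes, $t\mid\Sigma^\infty$ means that all prime factors of $t$ lie in $\Sigma$.

**Lemma 4 (maximum principle).** *Let $\Sigma$ be a finite set of primes. Let $Y\subset I$ satisfy $i\in Y\iff pi\in Y$ for all $p\in\Sigma$. Let $b:Y\to\mathbb C$ satisfy $(R_p)$ on $Y$ for $p\in\Sigma$, and suppose $b(i)\ll|i|^{n/2-\delta}$ for some $\delta>0$. If*
$$\sum_{t\mid\Sigma^\infty}t^{-n}b(ti)=0\qquad\text{for all }i\in Y\cap\bigcap_{p\in\Sigma}J_p,\tag{3}$$
*then $b=0$.*

*Proof.* We induct on $|\Sigma|$. The empty case is trivial. Choose $p\in\Sigma$ and put
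$$\Sigma'=\Sigma\setminus\{p\},\qquad Y'=Y\cap\bigcap_{\ell\in\Sigma'}J_\ell,\qquad b'(i)=\sum_{t\mid\Sigma'^\infty}t^{-n}b(ti).$$
By (b), we have $i\in Y'\iff pi\in Y'$, and $b'$ satisfies $(R_p)$. On $Y'$ define
$$v(i)=|i|^{-n/2}\sum_{k\ge0}p^{-kn}b'(p^ki).$$
Then $v(i)\ll|i|^{-\delta}$ and $b'(i)=|i|^{n/2}(v(i)-v(pi))$.

By (3), $v$ vanishes on $Y'\cap J_p$. For $i\in Y'\setminus J_p$, equation $(R_p)$ becomes
$$\big(p^n+\#\{j:pj=i\}\big)\,v(i)=p^n\,v(pi)+\sum_{pj=i}v(j).$$
So $v(i)$ is a weighted average of the values at its neighbours.

Suppose $v\ne0$. Only finitely many $i$ have $|i|$ below a given bound, so $|v|$ attains its maximum on a nonempty finite set. Choose $i$ in this set with $|i|$ largest. Then $i\notin J_p$, and the averaging identity forces $|v(pi)|=|v(i)|$. This is a contradiction.

Thus $v=0$, and so $b'=0$ on $Y'$. This is (3) for $\Sigma'$. ∎

**Proposition 5.** *If $g\in S_L^+$ is orthogonal to $\mathcal E_{U,L}$ for every admissible line $U$, then $g=0$.*

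*Proof.* Let $\Sigma$ be the set of primes dividing $2|L'/L|$. By Witt's theorem, admissibility of $\mathbb Qx$ depends only on the square class of $m=Q(x)$. We then call $m$ admissible. By (c), (d) and Lemma 3,
$$\sum_{t\ge1}b(ti)\,t^{-n-2s}\Big|_{s=0}=0\qquad\text{if $|i|$ is admissible and }i\in\bigcap_{p\in\Sigma}J_p.\tag{4}$$
On each fixed square class we have
$$b(i)\ll|i|^{n/4+\varepsilon}.\tag{5}$$
For even $n$ this is Deligne's bound, and it holds on all of $I$. For odd $n$ it follows from Deligne's bound for the Shimura lifts of the components of $g$. These lifts are cusp forms because $\kappa\ge5/2$ [Sh73, Ci].

**The case $n\ge3$.** Let $Y$ consist of all $i$ with $|i|$ in one admissible square class. By (5), the series (4) converges absolutely at $s=0$. By (b) and (5), Lemma 4 applies to
$$b^\sharp(i)=\sum_{t\text{ prime to }\Sigma}t^{-n}b(ti).$$
So $b^\sharp=0$ on $Y$, and Möbius inversion gives $b=0$ on $Y$.

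If $n\ge4$, every square class is admissible, and we are done. If $n=3$, then $x$ is inadmissible only if $x^\perp$ is split. Comparing determinants shows that this happens for at most one square class. So $g$ is supported on one square class. By (5), the series $\sum|b(i)|^2|i|^{-s}$ then converges for $\operatorname{Re}s>\kappa-\frac12$. By Rankin–Selberg, its residue at $s=\kappa$ is a positive multiple of $(g,g)$. Hence $g=0$.

**The case $n=2$.** Now (4) lies on the edge of convergence, and we use Hecke theory. Let $N$ be the level of $L$, and let $\chi=\left(\frac{|L'/L|}{\cdot}\right)$, an even character of order at most 2. The forms $h_\mu(\tau)=g_\mu(N\tau)$ lie in $S_2(\Gamma_1(N^2))$. For a prime $\ell\notin\Sigma$ they satisfy $\langle\ell\rangle h_\mu=\chi(\ell)h_{\mu/\ell}$ [McG, Lemma 4.6].

Let $H_\ell$ act on each $h_\mu$ as $\langle\ell\rangle^{-1}T_{\ell^2}$. It replaces $b(i)$ by
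$$\chi(\ell)b(\ell i)+\ell\,\mathbf 1_{\operatorname{ord}_\ell|i|>0}\,b(i)+\ell^2\chi(\ell)\sum_{\ell j=i}b(j).$$
Up to a sign and the addition of a scalar, this is the Hecke operator $T(\ell^2)$ of [BS, §4]. So it preserves $S_L^{(1)}$, and by (b) it preserves $S_L^+$.

Write $g=\sum_\alpha g_\alpha$ as a sum of simultaneous eigenforms in $S_L^+$. The eigenvalue of $H_\ell$ on $g_\alpha$ is $\ell(\beta_\ell+1+\beta_\ell^{-1})$, where $\beta_\ell$ is the ratio of the Satake parameters of a weight 2 newform $\phi_\alpha$. If $\epsilon=\operatorname{ord}_\ell|i|\in\{0,1\}$, the eigenvalue equation gives
$$\sum_{k\ge0}\chi(\ell)^kb_\alpha(\ell^ki)X^k=b_\alpha(i)\,\frac{(1+\ell X)^{1-\epsilon}}{(1-\beta_\ell\ell X)(1-\beta_\ell^{-1}\ell X)}.$$
Hence, if $m=|i|$ is squarefree outside $\Sigma$,
$$\sum_{t\text{ prime to }\Sigma}\frac{b_\alpha(ti)}{t^{2+2s}}=b_\alpha(i)\,\frac{L^\Sigma(1+2s,\operatorname{Ad}\phi_\alpha\otimes\chi)}{\zeta^\Sigma(2+4s)}\prod_{\ell\mid m,\ \ell\notin\Sigma}\big(1+\chi(\ell)\ell^{-1-2s}\big)^{-1}.\tag{6}$$

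The number $c_\alpha=L^\Sigma(1,\operatorname{Ad}\phi_\alpha\otimes\chi)$ is finite and nonzero. To see this, use
$$L^\Sigma(s,\phi_\alpha\times\tilde\phi_\alpha\otimes\chi)=L^\Sigma(s,\chi)\,L^\Sigma(s,\operatorname{Ad}\phi_\alpha\otimes\chi).$$
At $s=1$ the left side has a simple pole if $\phi_\alpha\otimes\chi\cong\phi_\alpha$, and is finite and nonzero otherwise [JS, Sha]. A newform of weight 2 has no self-twist by a nontrivial even character [Ri]. So the pole occurs exactly when $L^\Sigma(s,\chi)$ has one.

Put $g'=\sum c_\alpha g_\alpha\in S_L^+$. Let $Y$ consist of the $i$ for which $|i|$ is admissible and squarefree outside $\Sigma$. By (4), (5) and (6), the coefficients of $g'$ satisfy the hypotheses of Lemma 4. So they vanish on $Y$. It remains to deduce $g'=0$, which implies $g=0$.

If $V$ is isotropic, it is the sum of a hyperbolic plane and a multiple $V_0$ of the norm form of a real quadratic field $K$. By Witt cancellation, $m$ is admissible unless $V_0$ represents $m$. If $V$ is anisotropic, every $m$ is admissible, and we let $K$ be any real quadratic field. In both cases, for almost all primes $\ell$ inert in $K$, every $m$ of odd $\ell$-adic valuation is admissible.

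Expand a component $g'_\mu(N\tau)$ in terms of newforms $\phi=\sum a_\phi(m)q^m$. For $m_1\mid\Sigma^\infty$ and $m_2$ prime to $\Sigma$, its coefficient at $m_1m_2$ has the form $\sum_\phi c_\phi(m_1)a_\phi(m_2)$. Fix $m_1$ and $\phi_0$. Since $\phi_0$ has no self-twist by the character of $K$, there is a large inert prime $\ell$ with $a_{\phi_0}(\ell)\ne0$. Then
$$\sum_\phi c_\phi(m_1)a_\phi(\ell)\,a_\phi(m_2)=0$$
for all squarefree $m_2$ prime to $\Sigma\cup\{\ell\}$.

The functions $a_\phi$ are linearly independent on the squarefree integers prime to any given finite set of primes. Indeed, by strong multiplicity one, two newforms in a relation differ at some further prime, and that prime can be used to shorten the relation. Therefore $c_{\phi_0}(m_1)=0$. Hence $g'=0$. ∎

## 4. Proof of Theorem A

For an admissible line $U$, the form $\mathcal E_{U,L}-\mathcal E_{0,L}$ has coefficients $(d_U-d_0)(Z(i))$. Its constant term vanishes because $d_U(\xi)=d_0(\xi)=1$. By (a) it lies in $S_L^+$. By Lemma 3, $\mathcal E_{0,L}$ is orthogonal to cusp forms. So Proposition 5 gives
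$$S_L^+=\operatorname{span}\{\mathcal E_{U,L}-\mathcal E_{0,L}:\ U\text{ an admissible line}\}.\tag{7}$$
In particular, elements of $S_L^+$ satisfy all linear relations among the divisors $Z(i)$, as stated in §1.

**Part 1.** Write $\operatorname{div}F=\frac12\sum c(i)Z(i)$, where we may take $c(i)\in\mathbb Q$. The Baily–Borel boundary has codimension at least 2, so a power of $F$ is a rational section of a power of $\mathcal L$. Thus $\sum c(i)Z(i)$ is a multiple of $\xi$ in $CH^1$, and every $d_U-d_0$ kills it. By (7), the functional $g\mapsto\sum c(i)b(i)$ vanishes on $S_L^+$.

On $S_L^{(1)}$ this functional is therefore a finite linear combination of the functionals
$$g\mapsto b(i)-\sum_{pj=i}b(j)\qquad(i\notin J_p).$$
The combination can be taken rational, because $S_L^{(1)}$ has a basis with rational coefficients [McG]. Subtract it from $c$, and symmetrize under $\mu\mapsto-\mu$. By (a), the divisor $\sum c(i)Z(i)$ does not change. The new $c$ annihilates all cusp forms.

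By Borcherds' criterion [Bo99, Theorem 3.1], a symmetric $c$ that annihilates all cusp forms is the principal part of some $f\in M^!_{1-n/2}(\bar\rho_L)$. By [McG] we may take $f$ rational. For suitable $N$, the quotient $F^N/\Psi(Nf)$ is a nowhere vanishing section of a power of $\mathcal L$. This section and its inverse extend to the normal projective Baily–Borel compactification, on which $\mathcal L$ is ample. So the quotient is constant.

Suppose every $L_p$ splits a hyperbolic plane. By (c) and (d), every $i$ is $[x]$ for a primitive $x\in L'$. The order of $F$ along $\mathbb D_x$ is $\sum_{t\ge1}c(ti)$. Descending induction on $|i|$ gives $c(i)\in\mathbb Z$.

**Part 2.** The divisor is algebraic, so it involves finitely many orbits of divisors $\mathbb D_x$. By Lemma 1, each orbit is a rational multiple of some $Z(m,\varphi)$. For small enough $L$, all these $\varphi$ lie in $\mathcal S_L$ and $F$ is modular for $\Gamma_L$. Apply part 1.

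**Part 3.** Consider the map $\lambda\mapsto\lambda(\Theta_L)$ on the dual of the span of $\xi$ and the $Z(i)$. It is injective. By (a) and (7), its image is exactly $\mathbb C\mathcal E_{0,L}\oplus S_L^+$. This gives the dimension. It also shows that $\mathrm{KM}(g)=0$ if $g\perp S_L^+$. Conversely, if the cohomology class of $\mathrm{KM}(g)$ vanishes, then $(\mathcal E_{U,L},g)=d_U(\mathrm{KM}(g))=0$ for all admissible $U$. So $g\perp S_L^+$ by (7). ∎

**The split case must be excluded.** For $L=II_{2,2}$ we have $\mathbb D=\mathbb H\times\mathbb H$. The modular lambda function of $z_1$ has trivial divisor. The only Borcherds products for $L$ with trivial divisor are the powers of $\eta(z_1)\eta(z_2)$.

**Denominators are necessary.** Let $L=II_{26,2}(2)$. Borcherds' weight 12 form $\Phi_{12}$ for $II_{26,2}$ has divisor $\frac12Z(2,0)$ with respect to $L$. We show that it is not $\Psi(f)$ for any $f\in M^!_{-12}(\bar\rho_L)$ with integral principal part.

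Put $E^*(\tau)=2E_2(2\tau)-E_2(\tau)$, so $E^*\equiv1\bmod3$. Choose a nonzero isotropic $\nu\in L'/L$, and let
$$g=\sum_{\gamma\in\Gamma_0(2)\backslash \mathrm{SL}_2(\mathbb Z)}\big(\Delta(2\tau)E^*(\tau)(\mathfrak e_0-\mathfrak e_\nu)\big)|\gamma .$$
This cusp form has coefficients in $\mathbb Z[\frac12]$, and
$$g_0=\Delta(2\tau)E^*(\tau),\qquad \sum_\mu g_\mu(\tau)=2^{14}\tau^{-14}g_0(-1/\tau)=-2\Delta(\tau/2)E^*(\tau/2).$$
Hence $b(2,0)=1$ and $b(m,0)\equiv\sum_{2j=(m,0)}b(j)\bmod3$. Define $a$ by $b(i)=\sum_t\sum_{tj=i}a(j)$. Möbius inversion gives $a(m,0)\equiv0\bmod3$.

Suppose $c$ is the integral principal part of such an $f$. Let $c'$ be $c$ minus the indicator function of $(2,0)$. Every $j=(m,\mu)$ with $\mu\ne0$ is primitively represented, by Hensel's lemma and (d). Since $\sum c'(i)Z(i)=0$ as a divisor, we get $\sum_tc'(tj)=0$ for these $j$. Therefore
$$\sum_ic'(i)b(i)=\sum_ja(j)\sum_tc'(tj)\equiv0\bmod3 .$$
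So $\sum c(i)b(i)\equiv1\bmod3$. But this sum is $0$ by the residue theorem.

## 5. Higher codimension

From now on $r\ge1$ and $3r<n$. Then $n-2r\ge2$, so every positive definite $U$ with $\dim U\le r$ is admissible.

### 5.1. Convergence

The use of Cauchy–Schwarz in the next lemma follows Shimura [Sh96].

**Lemma 6.** *For $g\in S_L^{(r)}$ and rational $T>0$, the sum $\sum_a\|b_{T[a]}\|\,|\det a|^{-\sigma}$ over nonsingular $a\in M_r(\mathbb Z)/\mathrm{GL}_r(\mathbb Z)$ converges.*

*Proof.* Let $N(T')$ be the number of $a$ for which $T[a]$ is equivalent to $T'$. Since $3r<n$, we can write $\sigma=s_1+s_2$ with $s_1>\kappa$ and $s_2>r/2$. By Cauchy–Schwarz it suffices to bound two sums over $\mathrm{GL}_r(\mathbb Z)$-classes,
$$\sum_{T'}\|b_{T'}\|^2(\det T')^{-s_1}\qquad\text{and}\qquad\sum_{T'}N(T')^2(\det T')^{-s_2}.$$

For the first, integrate $\|g\|^2\det(\operatorname{Im}\tau)^\kappa$ against the Eisenstein series $\sum\det(\operatorname{Im}\gamma\tau)^{s}$ at $s=s_1-\kappa+\frac{r+1}2$. This series converges since $s>\frac{r+1}2$. Unfolding gives the first sum with weights $|\operatorname{Aut}T'|^{-1}$, and these weights are bounded below.

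The second sum is a constant times $\sum[\mathbb Z^r:M_1]^{-2s_2}$, taken over pairs $M_1,M_2$ of isometric sublattices of $(\mathbb Z^r,T)$. Write $M_2=hM_1$ with $h\in O(T)(\mathbb Q)$. Then $M_1\subset M_h:=\mathbb Z^r\cap h^{-1}\mathbb Z^r$. So the sum is at most a constant times
$$\prod_{j=0}^{r-1}\zeta(2s_2-j)\cdot\sum_h[\mathbb Z^r:M_h]^{-2s_2}.$$

The graph of $h$ is a maximal isotropic subspace of $T\oplus(-T)$. Its lattice of integral points has covolume proportional to $[\mathbb Z^r:M_h]$ for the metric $T\oplus T$. The sum of $\text{covolume}^{-s}$ over all rational maximal isotropic subspaces is the Siegel Eisenstein series of the split group $O(r,r)$. It converges for $s>r-1$ by Godement's criterion. Since $2s_2>r$, the lemma follows. ∎

Thus $u_g(x)=u_g(x,0)$ converges absolutely and uniformly on compact subsets of $V_T(\mathbb A_f)$, and is continuous. Let
$$\mathcal K_L=\{g\in S_L^{(r)}:\ (g,\mathcal E_{U,L})=0\text{ for all }U\text{ with }\dim U=r\}.$$
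By Lemmas 1 and 3, if $g\in\mathcal K_L$ then $u_g=0$ on $V_T(\mathbb A_f)$ for every $T>0$.

### 5.2. Removing the good primes

**Lemma 7.** *Let $\Sigma$ be a finite set of primes such that $L_p$ splits $r$ hyperbolic planes for all $p\notin\Sigma$. Put $R=\mathbb Z[1/p:p\in\Sigma]$. Let $g\in\mathcal K_L$ and $T>0$, and let $x\in V(\mathbb A_f)^r$ satisfy $Q(x_p)=T$ for $p\in\Sigma$. Then*
$$\sum_{a\in \mathrm{GL}_r(R)/\mathrm{GL}_r(\mathbb Z)}b_{T[a]}(xa)\,|\det a|^{-\sigma}=0.$$

*Proof.* For $p\notin\Sigma$ we may assume that $x_p\in(L_p')^r$ and that $T-Q(x_p)$ is half-integral, since otherwise every term vanishes. For a lattice $M=a\mathbb Z^r\subset R^r$ put $\beta(M)=b_{T[a]}(xa)|\det a|^{-\sigma}$.

Let $a_0\in M_r(R)$ be nonsingular. Apply Lemma 2 to $(T[a_0],x_pa_0)$ at each $p\notin\Sigma$, and keep $x_pa_0$ at each $p\in\Sigma$. This gives $x'\in V_{T[a_0]}(\mathbb A_f)$ with
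$$0=u_g(x')=|\det a_0|^{\sigma}\sum_{M\subset a_0R^r}\beta(M).$$
The sum converges absolutely. So the sum of $\beta(M)$ over the lattices contained in any given finite index submodule of $R^r$ vanishes.

By inclusion–exclusion, the sum of $\beta(M)$ over those $M$ that lie in no maximal submodule of index at most $X$ also vanishes. Letting $X\to\infty$ leaves the $M$ with $RM=R^r$. ∎

### 5.3. An Euler–Poincaré identity

In §§5.3–5.4 let $\Sigma$ be the set of primes dividing $2|L'/L|$. Let $P$ be their product, $R=\mathbb Z[1/P]$, and $G_R\subset G$ the inverse image of $\mathrm{Sp}_{2r}(R)$. Lemma 7 applies to this $\Sigma$. We assume
$$(L,L)\subset2P\mathbb Z.\tag{8}$$
This can always be arranged by replacing $L$ with $PL$.

Give $\mathbb Q^{2r}$ its standard symplectic form, write $\Lambda^\vee$ for the dual of a lattice $\Lambda$, and put $\Lambda_0=\mathbb Z^{2r}$. A *vertex lattice* is a lattice $\Lambda$ with
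$$R\Lambda=R^{2r},\qquad P\Lambda\subset\Lambda^\vee\subset\Lambda.$$
If $[\Lambda:\Lambda^\vee]=\prod_pp^{2j_p}$, put
$$w(\Lambda)=\prod_p(-1)^{j_p}p^{j_p^2}.$$

The Heisenberg group of $V\otimes\mathbb A_f^{2r}$ acts on $\mathcal S$ by unitary operators $\pi(y)$, and $\rho(\gamma)\pi(y)\rho(\gamma)^{-1}=\pi(\gamma y)$. The two standard Lagrangians act by translations and by multiplication by characters. For a vertex lattice $\Lambda$, condition (8) shows that half the symplectic form is integral on $\hat L\otimes\Lambda$. So $\pi$ restricts to a representation of this compact group.

Let $\Pi_\Lambda$ be the average of $\pi$ over $\hat L\otimes\Lambda$. It is an orthogonal projection of finite rank, so it extends to a map $\mathcal S'\to\mathcal S$. We have
$$\Pi_{\Lambda_0}\mathcal S=\mathcal S_L,\qquad \rho(\gamma)\Pi_\Lambda\rho(\gamma)^{-1}=\Pi_{\gamma\Lambda}\quad(\gamma\in G_R).$$

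**Lemma 8.** *If $\varphi$ lies in the span of $\rho(G_R)\mathcal S_L$, then for all large $k$*
$$\sum_{\Lambda\subset P^{-k}\Lambda_0}w(\Lambda)\,\Pi_\Lambda\varphi=\varphi,$$
*where the sum runs over vertex lattices.*

*Proof.* By equivariance, it suffices to treat $\varphi\in\mathcal S_L$, with $P^{-k}\Lambda_0$ replaced by an arbitrary lattice $\mathcal B\supset\Lambda_0$. The sum is finite, since $\mathcal B^\vee\subset\Lambda\subset\mathcal B$. Put
$$C(\Lambda)=\Lambda_0\cap P^{-1}\Lambda^\vee,\qquad\Lambda^+=\Lambda+C(\Lambda).$$
Then $\Lambda^+$ is a vertex lattice, and $\Lambda^+\subset\mathcal B$ if and only if $\Lambda\subset\mathcal B$. Also $\Pi_{\Lambda^+}\varphi=\Pi_\Lambda\varphi$, because $\hat L\otimes C(\Lambda)$ fixes $\varphi$. It is therefore enough to show that $w$ sums to zero on each fibre of $\Lambda\mapsto\Lambda^+$, except for the fibre $\{\Lambda_0\}$.

The lattice $C(\Lambda)$ depends only on $\Lambda+\Lambda_0$. Hence any $M$ in the image satisfies $M^+=M$. Since $M\subset P^{-1}M^\vee$, this gives $C(M)=\Lambda_0\cap M$. It follows that the fibre over $M$ consists of the vertex lattices $\Lambda$ with
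$$\Lambda+(\Lambda_0\cap M)=M.$$

The lattice $(\Lambda_0\cap M)+M^\vee$ is self-dual, by the modular law. So the image $Y$ of $\Lambda_0\cap M$ in the symplectic module $M/M^\vee$ is Lagrangian. The map $\Lambda\mapsto\Lambda^\vee/M^\vee$ identifies the fibre with the set of isotropic subgroups of $M/M^\vee$ that meet $Y$ trivially.

The sum of $w$ over the fibre factors over primes. Suppose the $p$-part of $M/M^\vee$ has dimension $2j$. It has $\binom ji_p\,p^{i(j-i)+i(i+1)/2}$ isotropic subspaces of dimension $i$ meeting $Y$ trivially. Indeed, one chooses the image modulo $Y$ and then a lift subject to a symmetry condition. With $a=j-i$, the factor at $p$ is
$$\sum_{i=0}^j\binom ji_pp^{i(j-i)+i(i+1)/2}(-1)^{j-i}p^{(j-i)^2}=p^{j(j+1)/2}\sum_{a=0}^j(-1)^a\binom ja_pp^{a(a-1)/2}.$$
This is zero for $j\ge1$, by the $q$-binomial theorem.

So only self-dual $M$ contribute. For these, $\Lambda_0\cap P^{-1}M=C(M)\subset M$. Thus $\Lambda_0/(\Lambda_0\cap M)$ has no $P$-torsion. But it is killed by a power of $P$. Hence $\Lambda_0\subset M$, and so $M=\Lambda_0$. ∎

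### 5.4. The test forms span

**Proposition 9.** *Assume (8). If $g\in\mathcal K_L$, then $(\Phi_L,g)=0$ for every invariant form $\Phi$.*

*Proof.* The Petersson projection onto cusp forms, taken over all congruence levels, commutes with $G$. So the cuspidal projection of an invariant form is again invariant. Let $\mathcal X\subset S_L^{(r)}$ be the space of all $\Pi_{\Lambda_0}\Phi$ with $\Phi$ a cuspidal invariant form. The forms $\mathcal E_U$ are invariant by (2), so $\mathcal K_L^\perp\subset\mathcal X$. We must prove equality. It suffices to construct an injection $\mathcal X\to S_L^{(r)}/\mathcal K_L$.

Let $\nu(\Lambda)\ge1$ be the number of self-dual lattices contained in a vertex lattice $\Lambda$. Put
$$A=\sum_{\Lambda\supset\Lambda_0}\frac{w(\Lambda)}{\nu(\Lambda)}\,\Pi_\Lambda .$$
This finite sum acts on $\mathcal S_L$ and commutes with $G_{\mathbb Z}$, so it acts on $S_L^{(r)}$. Let $\phi=\Pi_{\Lambda_0}\Phi\in\mathcal X$, and suppose that $A\phi=\sum b_Tq^T$ lies in $\mathcal K_L$. We show that $\phi=0$.

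*Step 1: localization.* Let $T\in\operatorname{Sym}_r(R)$ be positive definite. Only such $T$ occur in $\phi$. Let $\varphi_0\in\mathcal S_L$. We must show $\langle\Phi_T,\varphi_0\rangle=0$.

Let $\varphi$ be the average of $e(-\operatorname{tr}BT)\rho(\mathbf n(B))\varphi_0$ over $B\in P^{-l}\operatorname{Sym}_r(\mathbb Z)$, taken modulo a lattice of periods. Invariance of $\Phi$ gives $\langle\Phi_T,\varphi\rangle=\langle\Phi_T,\varphi_0\rangle$.

At each prime outside $\Sigma$, all the functions below are the characteristic function of $L_p^r$. We therefore regard them as functions on $V(\mathbb Q_\Sigma)^r$, where $\mathbb Q_\Sigma=\prod_{p\in\Sigma}\mathbb Q_p$. The function $\varphi$ is $\varphi_0$ cut off to the set where $Q(x)$ is close to $T$. We choose $l$ so large that $Q(x)$ is invertible on the support of $\varphi$.

*Step 2: absolute convergence.* The cosets $G_{\mathbb Z}\backslash G_R$ have representatives
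$$\gamma=\mathbf m(a^{-1})\mathbf n(B),\qquad a\in \mathrm{GL}_r^+(R)/\mathrm{SL}_r(\mathbb Z),\quad B\in\operatorname{Sym}_r(R)/a\operatorname{Sym}_r(\mathbb Z)a^t .$$
For $\Lambda\supset\Lambda_0$, invariance of $\Phi$ gives $(\Pi_\Lambda\phi)|\gamma=\Pi_{\gamma^{-1}\Lambda}\Phi$. By (1),
$$\langle\Pi_{\gamma^{-1}\Lambda}\Phi_T,\varphi\rangle=(\det a)^{-2\kappa}\,\mathcal I(F_{a,\Lambda},B),\tag{9}$$
where
$$F_{a,\Lambda}(x)=(\Pi_\Lambda\phi_{T[a]})(xa)\,\overline{\varphi(x)},\qquad \mathcal I(F,B)=\int F(x)\,e\big(\operatorname{tr}B(T-Q(x))\big)\,dx .$$

If $F_{a,\Lambda}(x)\ne0$, then $2Q(x)a=(x,xa)$ lies in a fixed compact set. Hence $a\in P^{-c}M_r(\mathbb Z)$ for a fixed $c$. The functions $F_{a,\Lambda}$ are then invariant under translation by one fixed open lattice. So they lie in a fixed finite-dimensional space of functions supported in $\operatorname{supp}\varphi$.

The map $Q$ is a submersion on this support. For $F$ in that space, the pushforward $Q_*F$ is therefore a Schwartz function on $\operatorname{Sym}_r(\mathbb Q_\Sigma)$. Consequently $\mathcal I(F,\cdot)$ is supported in a fixed compact group and is $O(\|F\|_\infty)$. Fourier inversion gives
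$$\int\mathcal I(F,B)\,dB=\int_{Q(x)=T}F(x)\,d_Tx\tag{10}$$
for a measure $d_Tx$ independent of $F$. Here $dB$ gives the integral matrices volume 1.

The closure of $a\operatorname{Sym}_r(\mathbb Z)a^t$ has volume $(\det a)^{-r-1}$, and $2\kappa-r-1=\sigma$. So the sum over $B$ of the absolute values of (9) is
$$O\big(\|\phi_{T[a]}\|\,(\det a)^{-\sigma}\big).$$
By Lemma 6 applied to $P^{-2c}T$, the series
$$\Xi=\sum_{\gamma\in G_{\mathbb Z}\backslash G_R}\ \sum_{\Lambda\supset\Lambda_0}\frac{w(\Lambda)}{\nu(\Lambda)}\,\langle\Pi_{\gamma^{-1}\Lambda}\Phi_T,\varphi\rangle$$
converges absolutely.

*Step 3: two evaluations of $\Xi$.* The lattices $\gamma^{-1}\Lambda_0$ run once through the self-dual vertex lattices. So each vertex lattice $M$ occurs $\nu(M)$ times as $\gamma^{-1}\Lambda$. Lemma 8 gives
$$\Xi=\lim_{k\to\infty}\sum_{M\subset P^{-k}\Lambda_0}w(M)\langle\Phi_T,\Pi_M\varphi\rangle=\langle\Phi_T,\varphi\rangle .$$

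On the other hand, summing (9) over $\Lambda$ first, with the weights $w/\nu$, replaces $\Pi_\Lambda\phi_{T[a]}$ by $b_{T[a]}$. The resulting function of $B$ is periodic under $a\operatorname{Sym}_r(\mathbb Z)a^t$. So its sum over $B$ is $(\det a)^{r+1}$ times its integral. By (10) and Lemma 6,
$$\Xi=\int_{Q(x)=T}\Big(\sum_{a\in \mathrm{GL}_r(R)/\mathrm{GL}_r(\mathbb Z)}b_{T[a]}(xa)|\det a|^{-\sigma}\Big)\overline{\varphi(x)}\,d_Tx .$$
This vanishes by Lemma 7. Hence $\phi=0$, and $A$ induces the required injection. ∎

### 5.5. Proof of Theorem B

**Part 1.** We prove the following by induction on $r$:

*If $z\in SC^r$ and $d_U(z)=0$ for all $U$ with $\dim U\le r$, then $z=0$.*

This suffices, because each $d_U$ is a multiple of the degree on a complete subvariety. The case $r=0$ is clear. The inductive step separates cuspidal and singular terms, as in the cohomological decomposition of [BZ].

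Choose $L$ satisfying (8) such that $z=\lambda(\Theta_L)$ for a linear functional $\lambda$ on $M_L^{(r)}$. Choose $g\in S_L^{(r)}$ such that $\lambda-(\cdot,g)$ vanishes on cusp forms. This difference is a finite combination of Fourier coefficients of singular index. Hence
$$z=\mathrm{KM}(g)+\xi z',\qquad z'\in SC^{r-1}.\tag{11}$$

For $\dim U<r$, Lemma 3 gives $d_U(\mathrm{KM}(g))=(\mathcal E_{U,L},g)=0$. So $d_U(z')=0$, and $z'=0$ by induction.

For $\dim U=r$ we now get $(\mathcal E_{U,L},g)=d_U(z)=0$. Thus $g\in\mathcal K_L$. Let $\lambda'$ be any linear functional on $CH^r$. By (F1), $\lambda'(\Theta)$ is an invariant form. Proposition 9 gives
$$\lambda'(z)=(\lambda'(\Theta)_L,g)=0.$$
Therefore $z=0$.

**Part 2.** If the cohomology class of $\mathrm{KM}(g)$ vanishes, then $g\in\mathcal K_L$. Lemma 7 with $\Sigma=\varnothing$ says that every coefficient $b_T(x)$ vanishes. So the lift is injective.

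Let $SC_L^r$ be the span of the $Z(T,\mu)$. A singular $T$ is $\mathrm{GL}_r(\mathbb Z)$-equivalent to some $\operatorname{diag}(T',0)$. Hence the singular coefficients of $\Theta_L$ span $\xi\,SC_L^{r-1}$. As in (11), the map
$$S_L^{(r)}\oplus SC_L^{r-1}\to SC_L^r,\qquad(g,z')\mapsto\mathrm{KM}(g)+\xi z'$$
is surjective. If $(g,z')$ maps to zero, the argument after (11) gives $z'=0$, and then $g=0$. So the map is bijective, and the dimension formula follows by induction. ∎
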